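\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

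\begin{document}
\title{Compact connected groups with a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The solution of the Banach--Ruziewicz problem shows that a compact connected Lie group contains a finite set with a spectral gap exactly when it is semisimple. We settle the corresponding question for all compact connected groups. Such a group has a spectral gap if and only if it is semisimple and the number of times that a simple Lie group $H$ occurs in it is at most exponential in $\dim H$.

More precisely, for every number of generators beyond an absolute constant, we determine the best possible gap up to absolute constants in the exponent. For example, the product over all $N$ of $\lfloor e^{N^2}\rfloor$ copies of $\SU(N)$ has a spectral gap.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
A tuple $(s_1,\dots,s_k)$ of elements of a compact group $G$ is said to have \emph{gap} $\eps$ if
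$$\frac1{2k}\sum_{i=1}^k\|s_if-f\|^2\geq\eps\|f\|^2$$
for every $f\in L^2(G)$ of mean zero, where $G$ acts by left translation. Write $\gamma_k(G)$ for the supremum of the gaps of $k$-tuples, and say that $G$ \emph{has a spectral gap} if $\gamma_k(G)>0$ for some $k$. This is the property behind the solution of the Banach--Ruziewicz problem by Margulis, Sullivan and Drinfeld \cite{Mar,Sul,Dr}. It follows from their work that a compact connected Lie group has a spectral gap if and only if it is semisimple. Many more tuples with a gap were later found in \cite{BG,BG2,BdS}.

A general compact connected semisimple group is a central quotient of a product of simple Lie groups, possibly infinite in number. To decide whether it has a spectral gap, one needs estimates which are uniform both in the ranks of the factors and in their multiplicities. The dependence on the rank was studied by Bourgain \cite{Bou}. It is also central to the theory of unitary designs, where Baer and Haah \cite{BH} proved a gap independent of $r$ for the walk on $\SU(2^r)$ by random Pauli rotations \cite{HLT}; that walk is not finitely supported. The dependence on the multiplicities has mostly been studied for finite groups. There, Lubotzky and Shomroni \cite{LS} have extended the construction of expanders from simple groups \cite{KLN} to high powers of simple groups of Lie type. As far as we know, no criterion for connected groups was available beyond the Lie case.

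In this paper we give a complete criterion. Let $G$ be a nontrivial compact connected group. For each simple, simply connected compact Lie group $H$, let $m_H$ be the number of factors of $G$ of type $H$ (see \S\ref{ss:structure}). If $G$ is semisimple, put
$$h(G)=\sup_{H:\,m_H\geq1}\frac{\log m_H}{\dim H}\in[0,\infty],$$
and otherwise put $h(G)=\infty$. We prove the following (see Theorem \ref{main again}).

\begin{thm}\label{main}
There are absolute constants $k_0$ and $C$ such that, for every nontrivial compact connected group $G$ and every $k\geq k_0$,
$$e^{-C(1+h(G)/k)}\leq\gamma_k(G)\leq729\,e^{-2h(G)/k}.$$
The upper bound holds for all $k\geq1$.
\end{thm}

\begin{rem}
Take $G=\prod_{N\geq2}\SU(N)^{\lfloor e^{N^2}\rfloor}$. This group has a spectral gap, and it has at least $\lfloor e^{N^2}\rfloor$ irreducible representations of each dimension $N\geq2$. So the bound $e^{O(N^2)}$ which a gap imposes on the number of such representations \cite{Was,HRV} is sharp for compact groups. Pisier \cite{Pi} had shown it to be sharp under a weaker requirement: that there be a gap in $\pi\otimes\bar\pi$, where $\pi$ is the sum of the representations being counted. Here the gap holds in all tensor products at once.
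\end{rem}

\begin{rem}
The theorem includes a gap which is uniform over all simple compact Lie groups, with boundedly many generators. That special case follows fairly quickly from the estimate of \cite{BH} and property (T), as we explain in \S\ref{sec:group theory}. The main work lies in reaching multiplicity $e^{c\dim H}$.
\end{rem}

The qualitative content of the theorem is as follows.

\begin{cor}\label{criterion}
For a nontrivial compact connected group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ has a spectral gap;
\item $\gamma_{k_0}(G)>0$;
\item $G$ is semisimple, and there is a finite $A$ with $m_H\leq A^{\dim H}$ for all $H$;
\item for some countable subgroup $\Gamma<G$, the Haar integral is the only $\Gamma$-invariant mean on $L^\infty(G)$.
\end{enumerate}
\end{cor}

\medskip
Let us describe the proof. It reduces to the case of a power $\SU(N)^X$, where $X$ is a finite set, and it has three parts. First we find boundedly many elements whose almost invariant vectors are almost fixed by the diagonal subgroup $D$. Second, we find $O(\log|X|)$ circles which, together with $D$, do the same for the whole power. This is a counting argument over the characters of a torus, modelled on the expanding orbits of \cite{ALW,MW}.

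When $|X|=e^{N^2}$ this leaves about $N^2$ circles, and we can afford only boundedly many generators. The third part, which is the new one, replaces $cN^2$ circles by a single conjugate of $D$. On vectors fixed by $D$, the infinitesimal displacement along a one-parameter subgroup $(e^{i\theta a_x})_{x\in X}$ depends only on the Gram matrix of the $a_x$. There is room in $\SU(N)$ for one such Gram matrix to dominate the average of those of $cN^2$ circles. To return from infinitesimal to actual displacements we prove a fourth moment inequality, by a computation in $\SO(4)$.

\medskip
Section \ref{sec:gaps} sets up the operator inequalities in which all our estimates are phrased. Section \ref{sec:group theory} contains the facts we need about compact groups, and the first part of the proof. The second and third parts occupy section \ref{sec:twisted}. In section \ref{sec:main} we deduce the theorem and the corollary, and mention some questions which they leave open.

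\section{Spectral gaps}\label{sec:gaps}

\subsection{}
All representations are continuous and unitary. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

\begin{defn}
Let $\pi$ be a representation of a compact group $G$. For a closed subgroup $K$, let $P_K$ be the orthogonal projection onto the $K$-fixed vectors, and let $Q_K=1-P_K$. For $g\in G$, and for a tuple $S=(s_1,\dots,s_k)$, put
$$\cE(g)=1-\tfrac12\bigl(\pi(g)+\pi(g)^{-1}\bigr),\qquad\Delta_S=\frac1k\sum_i\cE(s_i).$$
\end{defn}

Thus $\langle\cE(g)v,v\rangle=\frac12\|\pi(g)v-v\|^2$. An inequality between such operators is always meant to hold in every representation, and $A\lesssim B$ means $A\leq CB$. It is enough to check it in irreducible representations. It remains true after applying a continuous homomorphism to another compact group, since representations can be pulled back. By the Peter--Weyl theorem, $S$ has gap $\eps$ exactly when $\Delta_S\geq\eps Q_G$.

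The next three lemmas are standard. We use the first one freely.

\begin{lem}\label{words}
Suppose that $g$ is a product of at most $\ell$ elements of $K_1\cup\dots\cup K_p\cup\{g_1^{\pm1},\dots,g_q^{\pm1}\}$, where the $K_i$ are closed subgroups. Then
$$\cE(g)\leq2\ell^2\Bigl(\sum_iQ_{K_i}+\sum_j\cE(g_j)\Bigr).$$
If every element of a closed subgroup $K$ is such a product, then $Q_K$ satisfies the same bound.
\end{lem}
\begin{proof}
The triangle and Cauchy--Schwarz inequalities give $\cE(h_1\cdots h_\ell)\leq\ell\sum\cE(h_i)$. For $h\in K_i$ we have $\|\pi(h)v-v\|\leq2\|Q_{K_i}v\|$, so $\cE(h)\leq2Q_{K_i}$. Finally, $Q_K=\int_K\cE(g)\,dg$.
\end{proof}

\begin{lem}\label{tensorization}
Let $G=\prod_iG_i$ be a product of compact groups. Let $K_i(\omega)<G_i$ be random closed subgroups, defined on a common probability space. If $Q_{G_i}\leq A\int Q_{K_i(\omega)}\,d\omega$ for every $i$, then $Q_G\leq A\int Q_{\prod_iK_i(\omega)}\,d\omega$.
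\end{lem}
\begin{proof}
In a nontrivial irreducible representation of $G$, some $G_j$ acts nontrivially. It is normal, so it has no nonzero fixed vectors, and $Q_{G_j}=1=Q_G$. Now use $Q_{K_j(\omega)}\leq Q_{\prod_iK_i(\omega)}$.
\end{proof}

\begin{lem}\label{tuples}
Suppose that $Q_G\leq A(\Delta_{S_1}+\dots+\Delta_{S_p})$, where each tuple $S_i$ has length at most $\ell$. Then for every $k\geq p\ell$ there is a $k$-tuple with gap $1/(4pA)$.
\end{lem}
\begin{proof}
If a list of positive operators is extended to any greater length by cyclic repetition, the new average is at least half the old one. Extend each $S_i$ to length $\ell$ in this way, concatenate the results, and extend to length $k$.
\end{proof}

\section{Group theory}\label{sec:group theory}

\subsection{}\label{ss:structure}
We recall the structure of a compact connected group $G$ (see \cite[Theorem 9.24]{HM}). There is a family $(H_i)$ of simple, simply connected compact Lie groups such that $G$ is the quotient of $Z(G)^0\times\prod H_i$ by a totally disconnected central subgroup, and $G/Z(G)\cong\prod H_i/Z(H_i)$. We let $m_H$ be the number of $i$ with $H_i\cong H$. The group $G$ is \emph{semisimple} if $Z(G)^0=1$. If it is not, then it maps onto a circle.

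The following lemma lets us work with special unitary groups whose degrees lie in the set
$$\cN=\{2\}\cup\{8^r:r\geq4\}.$$

\begin{lem}\label{covering}
There is an absolute constant $q$ with the following property. For every simple, simply connected compact Lie group $H$, there are $N(H)\in\cN$ with $\rank H\leq qN(H)$, and $q$ homomorphisms $\SU(N(H))\to H$ such that $H$ is the product of their images.
\end{lem}
\begin{proof}
Let $\rho=\rank H$. For the finitely many $H$ with $\rho<8^4$, take $N(H)=2$. The Lie algebras of finitely many conjugates of a root $\SU(2)$ span that of $H$. The product of these conjugates is a neighbourhood of $1$, and a finite power of it is $H$.

Otherwise $H$ is classical. Let $N=N(H)$ be the largest power of $8$ with $N\leq\rho$. A chain of type $A_{\rho-1}$ in the Dynkin diagram gives a standard subgroup $\SU(\rho)$; let $L$ be a block $\SU(N)$ in it. Call a subgroup \emph{covered} if it lies in a product of boundedly many conjugates of $L$.

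The chain is a union of at most nine subchains of type $A_{N-1}$. So nine Weyl conjugates of the maximal torus of $L$ generate a subtorus of codimension one in the maximal torus of $H$. The Weyl group acts irreducibly, so one more conjugate gives the whole maximal torus. Hence every torus in $H$ is covered.

For a compact symmetric pair $(U,K)$ of connected groups we have $U=KAK$ with $A$ a torus (see \cite[Chapter V, Theorem 6.7]{Hel}). Also $K$ is the product of a torus and its simple factors. So a subgroup $U$ of $H$ is covered if the simple factors of $K$ are. The pairs
$$(\mathfrak{so}_{2\rho+1},\mathfrak{so}_{2\rho}),\qquad(\mathfrak{so}_{2\rho},\mathfrak u_\rho),\qquad(\mathfrak{sp}_\rho,\mathfrak u_\rho)$$
reduce us to covering the standard $\SU(n)$, where $n=\rho+1$ in type $A$ and $n=\rho$ otherwise. Since $n\leq8N$, three rounds of the pair $(\mathfrak{su}_n,\mathfrak s(\mathfrak u_{\lfloor n/2\rfloor}\oplus\mathfrak u_{\lceil n/2\rceil}))$ reduce us to blocks of size at most $N$. These are conjugate into $L$.
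\end{proof}

\subsection{}
We need two estimates which are uniform over all representations of $\SU(N)$. For the first, let $N=2^r$ with $r\geq1$, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Let $\cP$ be the set of the $N^2-1$ matrices, other than $1$, which are tensor products of $r$ members of $\{1,\sigma_1,\sigma_2,\sigma_3\}$. For $p\in\cP$, let $T_p$ be the circle $\{e^{i\theta p}\}$. We put
$$Z=\sigma_3\otimes1,\qquad W=\sigma_1\otimes1,\qquad T=T_Z.$$
Every $p\in\cP$ is conjugate to $Z$ under $\SU(N)$, and $WZW^{-1}=-Z$.

The following uniform gap is due to Baer and Haah \cite{BH}. We include a proof, which reduces to triples in the manner of Caputo's treatment of Kac's walk \cite{Cap}.

\begin{lem}\label{pauli}
We have $\displaystyle Q_{\SU(N)}\leq\frac{16}{|\cP|}\sum_{p\in\cP}Q_{T_p}$.
\end{lem}
\begin{proof}
Write $Q_p=Q_{T_p}$ and $\Sigma=\sum_pQ_p$. If $p$ and $p'$ commute, then $Q_pQ_{p'}\geq0$. Otherwise they lie in a unique triple $t=\{p,p',\pm ipp'\}\subset\cP$, whose circles are the three coordinate circles of a copy of $\SU(2)$. Each $p$ lies in $N^2/4$ such triples. Put $\Sigma_t=\sum_{p\in t}Q_p$.

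Consider the representation of $\SU(2)$ of spin $l>0$. If $l\notin\Z$, the circles have no fixed vectors. If $l\in\Z$, their fixed spaces are spanned by three unit vectors with mutual inner products $\lambda$, the value at $0$ of the $l$th Legendre polynomial. We have $-1/2\leq\lambda\leq3/8$. The Gram matrix of these vectors has eigenvalues $1+2\lambda$ and $1-\lambda$, so the sum of the three projections has norm at most $7/4$. Thus the spectrum of $\Sigma_t$ always lies in $\{0\}\cup[5/4,3]$, and $\Sigma_t^2-\Sigma_t\geq\Sigma_t/4$. Expanding the square, we get
$$\Sigma^2\geq\sum_t(\Sigma_t^2-\Sigma_t)\geq\frac14\sum_t\Sigma_t=\frac{N^2}{16}\Sigma.$$
The kernel of $\Sigma$ consists of the $\SU(N)$-fixed vectors, and the lemma follows.
\end{proof}

The second estimate concerns orthogonal frames. Correlation bounds of this kind appear in \cite{CCL}, and the proof is a coupling argument of the kind used in \cite{Ol}.

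\begin{lem}\label{angle}
Let $U\subset\C^N$ be a subspace of dimension $p<N/2$, let $K<\SU(N)$ be its pointwise stabilizer, and let $g\in\SU(N)$ satisfy $gU\perp U$. In any representation $\pi$ of $\SU(N)$, every $K$-fixed vector $z$ satisfies
$$|\langle\pi(g)z,z\rangle|\leq\|P_{\SU(N)}z\|^2+\sqrt{\frac p{N-p}}\,\|z\|^2.$$
\end{lem}
\begin{proof}
We may assume that $\pi$ is irreducible and nontrivial. Identify $\SU(N)/K$ with the manifold of orthonormal $p$-frames, viewed as $N\times p$ matrices with the Hilbert--Schmidt metric. The base point $\Phi_0$ is a frame spanning $U$. The group $K$ is transitive on the frames orthogonal to $\Phi_0$. Hence $g^{-1}\in KgK$, and $P_K\pi(g)P_K$ is self-adjoint. It suffices to bound its eigenvalues, so let $z\neq0$ be a $K$-fixed eigenvector with eigenvalue $\lambda$.

The function $f(h\Phi_0)=\langle\pi(h)z,z\rangle$ is smooth and nonconstant. It satisfies $\cM f=\lambda f$, where $\cM f(\Phi)$ is the average of $f$ over the frames $\Phi'$ orthogonal to $\Phi$.

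A tangent vector at $\Phi$ has the form $\Phi\alpha+\beta$, with $\alpha^*=-\alpha$ and $\Phi^*\beta=0$. It equals $Y\Phi$ for the skew-Hermitian matrix $Y=\Phi\alpha\Phi^*+\beta\Phi^*-\Phi\beta^*$. Now $\cM f(e^{tY}\Phi)$ is the average of $f(e^{tY}\Phi')$, and $Y\Phi'=-\Phi\beta^*\Phi'$. The mean square norm of $Y\Phi'$ is therefore $\frac p{N-p}\|\beta\|^2\leq\frac p{N-p}\|Y\Phi\|^2$. Differentiating at $t=0$, we obtain
$$|\lambda|\sup\|df\|=\sup\|d\cM f\|\leq\sqrt{\frac p{N-p}}\,\sup\|df\|.$$
Since $\sup\|df\|>0$, this is the required bound on $\lambda$.
\end{proof}

\subsection{}
We now deal with a product in which each factor occurs once. We use two known theorems.

\begin{thm}[Drinfeld \cite{Dr}; see also \cite{BG}]\label{drinfeld}
The group $\SU(2)$ has a spectral gap.
\end{thm}

\begin{thm}[Ershov and Jaikin-Zapirain \cite{EJ}]\label{EJ}
If $R$ is a finitely generated associative ring with $1$, then the group $\EL_3(R)$ generated by the elementary matrices has property (T).
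\end{thm}

\begin{prop}\label{base}
The group $G_0=\prod_{r\geq4}\SU(8^r)$ has a spectral gap.
\end{prop}
\begin{proof}
Call a closed subgroup $K<G_0$ \emph{controlled} if $Q_K\leq A\Delta_S$ for some number $A$ and some finite tuple $S$ in $G_0$. By Lemma \ref{words}, a closed subgroup is controlled if it lies in a finite product of conjugates of controlled subgroups. Write $Z_r$ and $W_r$ for the matrices $Z$ and $W$ of size $8^r$.

Let $\SL_{3r}(\F_2)$ act on $\C[\F_2^{3r}]$ by permutation matrices, and put $\Lambda=\prod_r\SL_{3r}(\F_2)<G_0$. Each matrix ring $M_r(\F_2)$ is generated by two elements, so $\EL_3(\F_2\langle x,y\rangle)$ maps onto each $\SL_{3r}(\F_2)$. These simple groups are pairwise non-isomorphic, so its image in $\Lambda$ is dense. By Theorem \ref{EJ}, $\Lambda$ is controlled.

A transvection acts as an involution whose $(-1)$-eigenspace has dimension $8^r/4$. Hence $W_r$ is a product of two $\SU(8^r)$-conjugates of it. So $\Xi=\prod_r\{1,W_r\}$ lies in a product of two conjugates of $\Lambda$, and is controlled. The circle $T_0=\{(e^{i\theta Z_r})_r\}$ lies in a copy of $\SU(2)$, and is controlled by Theorem \ref{drinfeld}.

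Let $\mathbb T=\prod_rT_{Z_r}$. A nontrivial character of $\mathbb T$ is a nonzero, finitely supported sequence of integers $(y_r)$. For random $\xi\in\Xi$, its restriction to $\xi T_0\xi^{-1}$ is given by $\sum\pm y_r$ with independent signs. This is nonzero with probability at least $1/2$. Therefore
$$Q_{\mathbb T}\leq2\int_\Xi Q_{\xi T_0\xi^{-1}}\,d\xi\lesssim Q_\Xi+Q_{T_0},$$
and $\mathbb T$ is controlled.

Up to scalars, an element of $\cP$ is a translation by a vector $a\in\F_2^{3r}$ composed with multiplication by $(-1)^b$, where $b$ is a linear form. The group $\SL_{3r}(\F_2)$ has four orbits on the pairs $(a,b)\neq(0,0)$, and so on the circles $T_p$. Choose representatives $p_{r,1},\dots,p_{r,4}$, and put $\mathbb T_i=\prod_rT_{p_{r,i}}$. Lemmas \ref{pauli} and \ref{tensorization} give
$$Q_{G_0}\lesssim\sum_{i=1}^4\int_\Lambda Q_{\lambda\mathbb T_i\lambda^{-1}}\,d\lambda\lesssim Q_\Lambda+\sum_{i=1}^4Q_{\mathbb T_i}.$$
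Each $\mathbb T_i$ is conjugate to $\mathbb T$, so $G_0$ is controlled.
\end{proof}

\section{Twisted diagonals}\label{sec:twisted}

\subsection{}
Throughout this section $N\geq2$ is a power of $2$, $X$ is a nonempty finite set, and we work in $\SU(N)^X$. No constant depends on $N$ or $X$.

\begin{defn}
We write $D$ for the diagonal copy of $\SU(N)$ in $\SU(N)^X$, and call its conjugates \emph{twisted diagonals}. For $\vartheta:X\to\R$ put $z(\vartheta)=(e^{i\vartheta(x)Z})_{x\in X}$. For $F:X\to\Z$, let $T(F)$ be the closed subgroup $\{z(\theta F):\theta\in\R\}$ of $T^X$.
\end{defn}

Let $\tau=e^{i\pi W/2}$. It has order $4$, and conjugation by it inverts $T$. For a function $b$ on $X$ with values in $\Z$ or $\Z/4$, put $\tau^b=(\tau^{b(x)})_x$. Then
\begin{equation}\label{flip}
\tau^b\,z(\vartheta)\,\tau^{-b}=z\bigl((-1)^b\vartheta\bigr).
\end{equation}
If $b$ takes values in $\{0,1\}$, then $\tau^b$ is conjugate under $D$ to $z(\pi b/2)$, and
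\begin{equation}\label{bit}
z(\theta b)=z(\theta/2)\,z\bigl(-\theta(-1)^b/2\bigr)\in D\cdot T\bigl((-1)^b\bigr)\qquad(\theta\in\R).
\end{equation}

\subsection{Controlling a power by few circles}
Fix $d\geq1$ with $|X|\leq2^d$, and identify $X$ with a subset of $\{0,1\}^d$. For $a\in\F_2^d$, put $\chi_a(x)=(-1)^{a\cdot x}$. The first lemma adapts the counting arguments of \cite{ALW,MW}.

\begin{lem}\label{code}
There are functions $\phi_1,\dots,\phi_{32d}:X\to\{\pm1\}$ such that, for every nonzero $y\in\Z^X$, the sum $\sum_xy_x\phi_j(x)\chi_a(x)$ is nonzero for at least $1/80$ of the pairs $(j,a)$.
\end{lem}
\begin{proof}
We may divide $y$ by the greatest common divisor of its entries and reduce modulo $3$. So it is enough to prove the same statement for nonzero $y\in\F_3^X$. Fix such a $y$, with support of size $r$. Call $\phi:X\to\{\pm1\}$ \emph{bad} if the function
$$u(a)=\sum_xy_x\phi(x)\chi_a(x)$$
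is nonzero on less than $1/40$ of $\F_2^d$.

Distinct characters $\F_2^d\to\F_3^\times$ are linearly independent. Hence there is a set $I\subset\F_2^d$ of size $r$ such that the matrix $(\chi_a(x))$, with $a\in I$ and $x$ in the support of $y$, is invertible. Every translate of $I$ has the same property. In particular $u$ is nonzero somewhere on every translate of $I$, and so on at least $1/r$ of $\F_2^d$. Thus no $\phi$ is bad if $r\leq40$.

Suppose that $r>40$, and take $\phi$ uniformly at random. The vanishing of $u$ at $j$ given points of a translate of $I$ is a system of $j$ independent linear equations in the values of $\phi$. It has probability at most $2^{-j}$. So the probability that $u$ has at most $r/20$ nonzero values on a given translate is at most
$$\binom r{\lfloor r/20\rfloor}2^{-19r/20}\leq2^{0.29r-0.95r}.$$
If $\phi$ is bad, this event occurs for at least half of the translates. By Markov's inequality, $\phi$ is bad with probability at most $2^{1-0.66r}\leq2^{-r/2}$.

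Choose the $\phi_j$ independently. The probability that at least half of them are bad for $y$ is at most $2^{32d}2^{-8dr}\leq2^{-4dr}$. There are at most $(2|X|)^r\leq2^{2dr}$ vectors $y$ with support of size $r$, and $\sum_{r\geq1}2^{-2dr}<1$. So some choice works for all $y$.
\end{proof}

\begin{lem}\label{signs}
There are functions $f_1,\dots,f_{96d}:X\to\{\pm1\}$ such that
$$Q_{\SU(N)^X}\lesssim Q_D+\frac1{96d}\sum_jQ_{T(f_j)}.$$
\end{lem}
\begin{proof}
Each subgroup $T_p^X$ is conjugate to $T^X$ under $D$. So Lemmas \ref{pauli} and \ref{tensorization} give $Q_{\SU(N)^X}\lesssim Q_D+Q_{T^X}$. Checking on each character $y\in\Z^X$ of $T^X$, we see from Lemma \ref{code} that
$$Q_{T^X}\leq\frac{80}{32d\cdot2^d}\sum_{j,a}Q_{T(\phi_j\chi_a)}.$$

Define a homomorphism $\omega:(\Z/4)^d\to\SU(N)^X$ by $\omega(a)=(\tau^{a\cdot x})_x$, and let $\Omega$ be its image. By \eqref{flip}, $T(\phi_j\chi_a)$ is conjugate to $T(\phi_j)$ under $\Omega$. Hence $Q_{T(\phi_j\chi_a)}\lesssim Q_\Omega+Q_{T(\phi_j)}$.

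It remains to bound $Q_\Omega$, which we do as in \cite{AR}. Choose $a_1,\dots,a_{32d}\in(\Z/4)^d$ independently and uniformly. By Hoeffding's inequality, the real part of a given nontrivial character has average more than $1/2$ on the $a_j$ with probability at most $e^{-4d}<4^{-d}$. So for some choice we have
$$Q_\Omega\leq\frac2{32d}\sum_j\cE(\omega(a_j)).$$
Write $a_j\cdot x\equiv b_j(x)+2b_j'(x)\pmod4$, with $b_j,b_j':X\to\{0,1\}$. Then $\omega(a_j)=\tau^{b_j}(\tau^{b_j'})^2$, and \eqref{bit} gives
$$\cE(\omega(a_j))\lesssim Q_D+Q_{T((-1)^{b_j})}+Q_{T((-1)^{b_j'})}.$$
We take the $f_j$ to be the functions $\phi_j$, $(-1)^{b_j}$ and $(-1)^{b_j'}$.
\end{proof}

We can shorten this list, at the price of a smaller gap, by storing several signs as the digits of one integer.

\begin{lem}\label{digits}
Let $J$ and $L$ be positive integers with $JL\geq96d$. There are functions $F_1,\dots,F_J:X\to\Z\cap[0,4^L]$ and elements $t_j\in T(F_j)$ such that
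$$Q_{\SU(N)^X}\leq C^L\Bigl(Q_D+\frac1J\sum_j\cE(t_j)\Bigr).$$
\end{lem}
\begin{proof}
Extend the list in Lemma \ref{signs} to length $JL$ by cyclic repetition, which costs a factor of at most $2$. Divide it into $J$ lists of length $L$. Let one of these be $(-1)^{b_0},\dots,(-1)^{b_{L-1}}$, with $b_i:X\to\{0,1\}$, and put
$$F=\sum_i4^ib_i,\qquad t=z(4^{1-L}\pi F/2).$$
By Lemma \ref{words}, it suffices to show that every element of every $T((-1)^{b_i})$ is a word of length at most $C^L$ in $D\cup\{t^{\pm1}\}$.

Let $\ell_i$ be the word length of $z(\pi b_i/2)$. Then $\tau^{b_i}$ has length at most $\ell_i+2$. By \eqref{flip}, the elements of $T((-1)^{b_i})$ have length at most $2\ell_i+5$. By \eqref{bit}, each $z(\theta b_i)$ has length at most $2\ell_i+6$. Now
$$t^{4^{L-1-i}}=z(\pi b_i/2)\prod_{j<i}z(4^{j-i}\pi b_j/2),$$
because the higher digits contribute multiples of $2\pi$. Thus $\ell_i\leq4^L+\sum_{j<i}(2\ell_j+6)$. By induction, $\ell_i+3\leq3^i(4^L+3)$.
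\end{proof}

\subsection{One twisted diagonal controls many circles}
Give $M_n(\C)$ the real inner product $\langle\alpha,\beta\rangle=\frac1n\re\tr(\alpha\beta^*)$, with norm $\|\cdot\|_2$. We begin by showing that Gram matrices of unitaries can dominate all bounded Gram matrices of rank up to $cn^2$.

\begin{lem}\label{gram}
For every $n\geq1$ there is an integer $J\geq cn^2$ with the following property. Given vectors $\xi_x$ $(x\in X)$ in the Euclidean unit ball of $\R^J$, there are unitary matrices $u_x$ of size $2n$ such that
$$\Bigl\|\sum_x\lambda_xu_x\Bigr\|_2\geq c\,\Bigl|\sum_x\lambda_x\xi_x\Bigr|\qquad\text{for all }\lambda\in\R^X.$$
\end{lem}
\begin{proof}
We use Milman's form of Dvoretzky's theorem (see \cite[\S2 and Example 3.3]{FLM}). It says that if a norm on $\R^m$ is at most the Euclidean norm and has median at least $\eta$ on the unit sphere, then it is at least $\eta/2$ times the Euclidean norm on a subspace of dimension at least $c(\eta)m$.

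Apply this to $\|e\|_1=\frac1n\tr|e|$ on $M_n(\C)$. We have $\|e\|_1\leq\|e\|_2$ and $\|e\|_2^2\leq\|e\|_1\|e\|_{\mathrm{op}}$. By the usual bound for the norm of a Gaussian matrix, $\|e\|_{\mathrm{op}}\leq C$ on more than half of the unit sphere. So there is a real subspace $E$, of dimension $J\geq cn^2$, on which $\|e\|_1\geq c_0\|e\|_2$ with $c_0>0$ absolute. Identify $E$ isometrically with $\R^J$.

The functional $e\mapsto c_0\langle e,\xi_x\rangle$ on $E$ has norm at most $1$ for $\|\cdot\|_1$. By the Hahn--Banach theorem, there is a matrix $v_x$ with $\|v_x\|_{\mathrm{op}}\leq1$ whose orthogonal projection to $E$ is $c_0\xi_x$. The singular value decomposition lets us write $v_x=(u_x'+u_x'')/2$ with $u_x'$ and $u_x''$ unitary. Put $u_x=u_x'\oplus u_x''$. By convexity,
$$\Bigl\|\sum\lambda_xu_x\Bigr\|_2^2\geq\Bigl\|\sum\lambda_xv_x\Bigr\|_2^2\geq c_0^2\Bigl|\sum\lambda_x\xi_x\Bigr|^2.\qedhere$$
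\end{proof}

\begin{prop}\label{key}
Suppose that $N\geq2^{11}$. There is an integer $J=J(N)\geq cN^2$ with the following property. For every $B\geq1$ and all functions $F_1,\dots,F_J:X\to\Z\cap[-B,B]$, there is an $s\in\SU(N)^X$ such that
$$\frac1J\sum_jQ_{T(F_j)}\lesssim B^2\bigl(Q_D+Q_{sDs^{-1}}\bigr).$$
\end{prop}
\begin{proof}
{\sl Step 1: choosing $s$.}
Put $n=N/2^{11}$, and view $\C^N$ as a sum of $1024$ blocks of dimension $2n$. Take $J$ from Lemma \ref{gram}, and apply that lemma to the vectors $\xi_x=B^{-1}J^{-1/2}(F_j(x))_j$. Let $s_x$ be the block matrix $\diag(u_x,u_x,1,\dots,1)$, multiplied by a scalar so as to have determinant $1$. With $E_{ij}$ denoting matrix units of size $1024$, put
$$a_x=i(E_{13}\otimes u_x-E_{31}\otimes u_x^*),\qquad a_x'=i(E_{24}\otimes u_x-E_{42}\otimes u_x^*).$$
These are the conjugates by $s_x$ of $i(E_{13}-E_{31})\otimes1$ and $i(E_{24}-E_{42})\otimes1$.

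Fix a finite-dimensional representation $\pi$ of $\SU(N)^X$. For a family $b=(b_x)$ of traceless Hermitian matrices, let $\hat b$ be the self-adjoint operator with $\pi((e^{i\theta b_x})_x)=e^{i\theta\hat b}$. Put
$$A=\hat a,\qquad A'=\widehat{a'},\qquad P=P_D,\qquad M=PA^2P,\qquad R=\frac1J\sum_jQ_{T(F_j)}.$$
Note that $A$ annihilates every vector fixed by $sDs^{-1}$.

\smallskip
{\sl Step 2: comparing second moments.}
We claim that
\begin{equation}\label{second}
PRP\lesssim B^2M.
\end{equation}
Let $e$ run over an orthonormal basis of the traceless Hermitian matrices for the trace form. Let $\hat e_x$ be the operator attached to the family equal to $e$ at $x$ and to $0$ elsewhere. For a real symmetric matrix $\kappa$ indexed by $X$, define
$$\Theta(\kappa)=\frac1{N^2-1}\sum_e\sum_{x,y}\kappa_{xy}P\hat e_x\hat e_yP.$$
If $\kappa$ is positive semidefinite then so is $\Theta(\kappa)$, as one sees by writing $\kappa$ as a sum of matrices $(\lambda_x\lambda_y)$. Schur's lemma for the adjoint representation gives
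$$\int_{\SU(N)}gb_xg^{-1}\otimes gb_yg^{-1}\,dg=\frac{\tr(b_xb_y)}{N^2-1}\sum_ee\otimes e.$$
The operator $P\hat b^2P$ does not change when $b$ is conjugated by an element of $D$. Averaging over $D$, we find that
$$P\hat b^2P=\Theta\bigl((\tr b_xb_y)_{x,y}\bigr).$$

Let $b_j=(F_j(x)Z)_x$. The operator $\hat b_j$ has integer eigenvalues, so $Q_{T(F_j)}\leq\hat b_j^2$. For $\lambda\in\R^X$, the choice of the $u_x$ gives
\begin{align*}
\frac1J\sum_j\tr\Bigl(\sum_x\lambda_xF_j(x)Z\Bigr)^2&=NB^2\Bigl|\sum_x\lambda_x\xi_x\Bigr|^2\\
&\lesssim B^2\cdot4n\Bigl\|\sum_x\lambda_xu_x\Bigr\|_2^2=B^2\tr\Bigl(\sum_x\lambda_xa_x\Bigr)^2.
\end{align*}
So the average of the Gram matrices of the $b_j$ is at most $CB^2$ times the Gram matrix of $a$. Applying $\Theta$ proves \eqref{second}.

\smallskip
{\sl Step 3: a computation in $\SO(4)$.}
Let $w$ be a vector fixed by $D$. We claim that
\begin{equation}\label{so4}
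\|A^2w\|^2\leq9\langle A^2w,A'^2w\rangle+4\|Aw\|^2.
\end{equation}
Let $\SO(4)$ act on the first four blocks by $g\otimes1$. This gives a subgroup of $D$. Conjugate it by $s$, and restrict $\pi$ to the resulting copy of $\SO(4)$. Write $L_{jk}$ for the operator corresponding to $i(E_{jk}-E_{kj})$, so that $A=L_{13}$ and $A'=L_{24}$. Rotations in the planes $(1,2)$ and $(3,4)$ commute with every $s_x$, so they still lie in $D$. Hence $L_{12}w=L_{34}w=0$.

Under $\mathfrak{so}_4=\mathfrak{su}_2\oplus\mathfrak{su}_2$, the operators
$$I_3=\tfrac12(L_{12}+L_{34}),\qquad I_1=\tfrac12(L_{13}-L_{24})$$
are spin operators about perpendicular axes for the first summand. The same is true of $I_3'=\frac12(L_{12}-L_{34})$ and $I_1'=\frac12(L_{13}+L_{24})$ for the second. We have $A=I_1+I_1'$ and $A'=I_1'-I_1$, while $I_3w=I_3'w=0$.

Decompose into irreducible representations of $\SO(4)$. It then suffices to prove \eqref{so4} for a vector $e_l\otimes e_{l'}$, where $e_l$ is a unit vector of weight zero in the representation of integer spin $l$. Put $\mu=l(l+1)/2$ and $\mu'=l'(l'+1)/2$. The odd moments of $I_1$ at $e_l$ vanish. By the formulas for the raising and lowering operators, $I_1^2e_l$ is the sum of $\mu e_l$ and two vectors of weights $\pm2$, each of squared norm $\mu(\mu-1)/4$. So the second and fourth moments of $I_1$ are $\mu$ and $(3\mu^2-\mu)/2$. At $e_l\otimes e_{l'}$ we therefore have the expectations
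\begin{align*}
\langle A^2\rangle&=\mu+\mu',\\
\langle A^4\rangle&=\tfrac32(\mu^2+\mu'^2)+6\mu\mu'-\tfrac12(\mu+\mu'),\\
\langle A^2A'^2\rangle&=\tfrac32(\mu^2+\mu'^2)-2\mu\mu'-\tfrac12(\mu+\mu').
\end{align*}
Thus $9\langle A^2A'^2\rangle+4\langle A^2\rangle-\langle A^4\rangle=12(\mu-\mu')^2\geq0$, as claimed.

\smallskip
{\sl Step 4: bounding the fourth moment.}
Keep $w$ as above. Let $U$ be the sum of blocks $1$ and $3$. The pointwise stabilizer of $U$ in $D$ commutes with every $a_x$, so it fixes $A^2w$. Let $g\in D$ be the block permutation $(1\,2)(3\,4)$. Then $gU\perp U$ and $ga_xg^{-1}=a_x'$, so $A'^2w=\pi(g)A^2w$. Since $\sqrt{2/1022}<1/18$, Lemma \ref{angle} gives
$$\langle A^2w,A'^2w\rangle\leq\|Mw\|^2+\tfrac1{18}\|A^2w\|^2.$$
Substituting this in \eqref{so4}, and using $\|Aw\|^2=\langle Mw,w\rangle$, we get
\begin{equation}\label{fourth}
\|A^2w\|^2\leq18\langle(M^2+M)w,w\rangle.
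\end{equation}

\smallskip
{\sl Step 5: passing to the projections.}
Let $v$ be fixed by $D$. Then $w=(1+M)^{-1}v$ is also fixed by $D$. Put
$$\delta=\langle(M^2+M)w,w\rangle=\langle Mw,v\rangle=\langle A^2w,v\rangle.$$
The image of $A$ is orthogonal to the vectors fixed by $sDs^{-1}$. So \eqref{fourth} gives
$$\delta\leq\|A^2w\|\,\|Q_{sDs^{-1}}v\|\leq\sqrt{18\delta}\,\|Q_{sDs^{-1}}v\|,$$
whence $\delta\leq18\|Q_{sDs^{-1}}v\|^2$. On the other hand, $v=w+Mw$ and $0\leq R\leq1$. By \eqref{second},
$$\langle Rv,v\rangle\leq2\langle Rw,w\rangle+2\|Mw\|^2\lesssim B^2\delta\lesssim B^2\|Q_{sDs^{-1}}v\|^2.$$
For an arbitrary vector $v$, apply this to $Pv$. The proposition follows, because $\langle Rv,v\rangle\leq2\langle RPv,Pv\rangle+2\|Q_Dv\|^2$ and $\|Q_{sDs^{-1}}Pv\|\leq\|Q_{sDs^{-1}}v\|+\|Q_Dv\|$.
\end{proof}

\section{The main result}\label{sec:main}

\subsection{}
We first treat products of special unitary groups.

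\begin{prop}\label{unitary}
Let $\eta\geq1$. For each $N\in\cN$, let $X_N$ be a finite set with $|X_N|\leq e^{\eta N^2}$. Then for every $k\geq1$, the group $G_1=\prod_{N\in\cN}\SU(N)^{X_N}$ has a tuple of length at most $Ck$ with gap $e^{-C(1+\eta/k)}$.
\end{prop}
\begin{proof}
Gaps pass to quotients, so we may assume that every $X_N$ is nonempty. For $X_N$ we can take $d\leq2\eta N^2$ in \S4.2. Hence there is a positive integer $L\leq C(1+\eta/k)$ for which Lemma \ref{digits} applies with $J=k$ when $N=2$, and with $J=kJ(N)$ when $N>2$.

For $N=2$, that lemma and Theorem \ref{drinfeld} give
$$Q_{\SU(2)^{X_2}}\leq C^L(\Delta_{S_1}+\Delta_{S_2}),$$
where $S_1$ has bounded length and $S_2$ has length $k$.

For $N>2$, write $D_N$ for the diagonal of $\SU(N)^{X_N}$. In Lemma \ref{digits} we have $\cE(t_j)\leq2Q_{T(F_j)}$. Divide the functions $F_j$ into $k$ lists of length $J(N)$, and apply Proposition \ref{key} to each list with $B=4^L$. We obtain elements $s_{N,1},\dots,s_{N,k}$ with
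$$Q_{\SU(N)^{X_N}}\leq C^L\Bigl(Q_{D_N}+\frac1k\sum_{i=1}^kQ_{s_{N,i}D_Ns_{N,i}^{-1}}\Bigr).$$
Put $G_2=\prod_{N>2}\SU(N)^{X_N}$, $\mathbf D=\prod_{N>2}D_N$ and $s_i=(s_{N,i})_N$. By Lemmas \ref{tensorization} and \ref{words},
$$Q_{G_2}\leq C^L\Bigl(Q_{\mathbf D}+\frac1k\sum_i\cE(s_i)\Bigr).$$
The group $\mathbf D$ is isomorphic to $G_0$. So Proposition \ref{base} gives $Q_{\mathbf D}\lesssim\Delta_{S_3}$ for a tuple $S_3$ of bounded length.

Finally, $Q_{G_1}\leq Q_{\SU(2)^{X_2}}+Q_{G_2}$. We conclude by applying Lemma \ref{tuples} to $S_1$, $S_2$, $S_3$ and $(s_1,\dots,s_k)$.
\end{proof}

We can now prove Theorem \ref{main}.

\begin{thm}\label{main again}
There are absolute constants $k_0$ and $C$ such that, for every nontrivial compact connected group $G$ and every $k\geq k_0$,
$$e^{-C(1+h(G)/k)}\leq\gamma_k(G)\leq729\,e^{-2h(G)/k}.$$
The upper bound holds for all $k\geq1$.
\end{thm}
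\begin{proof}
{\sl The lower bound.} We may assume that $h=h(G)$ is finite and, since gaps pass to quotients, that $G=\prod_HH^{m_H}$. With the notation of Lemma \ref{covering}, put
$$X_N=\{(H,i):N(H)=N,\ 1\leq i\leq m_H\}.$$
There are at most $CN$ groups $H$ with $N(H)=N$, and each has dimension at most $CN^2$. So $|X_N|\leq e^{\eta N^2}$ with $\eta=C(1+h)$.

Applied in each coordinate, Lemma \ref{covering} gives homomorphisms $\Psi_1,\dots,\Psi_q:G_1\to G$ whose images have product $G$. Thus $Q_G\lesssim\sum_iQ_{\Psi_i(G_1)}$. For any $k'\geq1$, Proposition \ref{unitary} now provides a tuple $S$ in $G_1$, of length at most $Ck'$, such that
$$Q_G\leq e^{C(1+h/k')}\sum_{i=1}^q\Delta_{\Psi_i(S)}.$$
Take $k_0$ to be a sufficiently large absolute constant, put $k'=\lfloor k/k_0\rfloor$, and apply Lemma \ref{tuples}.

\smallskip
{\sl The upper bound.} This is the packing argument of \cite{Was,HRV}. Suppose that $(s_1,\dots,s_k)$ has gap $\eps>0$; necessarily $\eps\leq2$. By Dirichlet's approximation theorem, no finite tuple in a circle has a positive gap. So $G$ is semisimple.

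Fix $H$ with $m_H\geq1$, and let $\mathfrak h$ be its Lie algebra. Every element of $\Ad H$ is $e^{\ad Y}$ for some $Y\in\mathfrak h$ with $\|\ad Y\|_{\mathrm{op}}\leq2\pi$, since we may take $Y$ to be conjugate into the closed fundamental alcove. The exponential map is $1$-Lipschitz on skew-adjoint operators. By the volume bound for covering a ball in a normed space, $\Ad H$ is therefore covered by at most
$$(1+8\pi/\sqrt\eps)^{\dim H}\leq(27/\sqrt\eps)^{\dim H}$$
balls of radius $\sqrt\eps/2$ in the operator norm.

Each factor of type $H$ gives a surjection $G\to\Ad H$. Suppose that $m_H>(27/\sqrt\eps)^{k\dim H}$. Then two of these surjections, $\alpha$ and $\beta$, satisfy $\|\alpha(s_i)-\beta(s_i)\|_{\mathrm{op}}\leq\sqrt\eps$ for all $i$. Let $G$ act on $\operatorname{End}(\mathfrak h_\C)$, with the Hilbert--Schmidt norm, by $Y\mapsto\alpha(g)Y\beta(g)^{-1}$. There are no nonzero fixed vectors. But the unit vector $v=(\dim H)^{-1/2}\cdot1$ has $\langle\cE(s_i)v,v\rangle\leq\eps/2$ for all $i$, which contradicts the gap.

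Hence $e^{h(G)/k}\leq27/\sqrt\eps$, which is the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
Condition (3) says that $h(G)<\infty$, so the theorem shows that (1), (2) and (3) are equivalent.

For (4) we use the following theorem of Rosenblatt and Schmidt \cite{Ros,Sch}. Let a countable group act ergodically on a nonatomic standard probability space, preserving the measure. Then the integral is the only invariant mean on $L^\infty$ if and only if the representation on the functions of mean zero in $L^2$ has no almost invariant vectors.

If (3) holds, then $G$ is metrizable. The subgroup generated by a tuple with a positive gap acts ergodically, and so satisfies (4).

Conversely, suppose that (4) holds but $h(G)=\infty$. Then $G$ has a metrizable quotient $G'$ with $h(G')=\infty$, namely a circle or a product of countably many adjoint factors. A $\Gamma$-invariant mean on $L^\infty(G')$ extends to one on $L^\infty(G)$, by first averaging over the kernel. So it is the Haar integral. In particular $\Gamma$ is ergodic on $G'$. By the theorem just quoted, some finite tuple in $\Gamma$ has a positive gap in $G'$. This contradicts Theorem \ref{main again}.
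\end{proof}

\subsection{}
We close with three limitations of these results. First, the constant $C$ in Theorem \ref{main again} is large, and we have not determined the exact rate at which $\gamma_k(G)$ decays with $h(G)/k$. Second, the tuples are not explicit, since Lemmas \ref{code}, \ref{signs} and \ref{gram} rest on random choices.

Third, condition (4) of Corollary \ref{criterion} concerns countable subgroups. It implies that the Haar integral is the only mean invariant under all of $G$ when $h(G)<\infty$. For a semisimple group with $h(G)=\infty$, our arguments do not decide whether there are other means invariant under the whole group.

\end{document}
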